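# Periodic Points on Algebraic Varieties for Polynomial Diffeomorphisms of $\mathbf C^2$

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

The subject of this paper is the position of the periodic points of a *Hénon map*, by which we mean a polynomial automorphism $f$ of $\mathbf C^2$ of dynamical degree $d>1$. Bedford, Lyubich and Smillie [BLS2] proved that these points are equidistributed with respect to the measure of maximal entropy $\mu$. An algebraic curve can therefore contain only a vanishing proportion of them. We determine when it contains infinitely many.

Call a curve $C$ a *symmetry line* of $f$ if it is the fixed point set of a polynomial involution $\sigma$ with $\sigma f^a\sigma=f^{-a}$ for some $a\ge1$. For example, $\{x=y\}$ is a symmetry line of $(x,y)\mapsto(p(x)-y,x)$. Dujardin and Favre [DF] showed that a symmetry line contains infinitely many periodic points, and they conjectured the converse. This is the dynamical Manin–Mumford conjecture for polynomial automorphisms of the plane.

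**Theorem 1.** *An irreducible algebraic curve in $\mathbf C^2$ contains infinitely many periodic points of a complex Hénon map $f$ if and only if it is a symmetry line of $f$.*

**Corollary 1.** *If an irreducible curve $C$ contains infinitely many periodic points of $f$, then $C$ is isomorphic to $\mathbf C$ and the Jacobian of $f$ is a root of unity.*

Under the same hypothesis, it was proved in [DF] that the Jacobian and its Galois conjugates have modulus 1. With an additional transversality assumption, the Jacobian was shown there to be a root of unity. To our knowledge the existence of the symmetry has remained open (cf. [X]).

More generally, we find the algebraic relations among periodic points of any number of maps. Let $F=f_1\times\dots\times f_r$ be a product of Hénon maps, acting on points $(x_1,\dots,x_r)\in(\mathbf C^2)^r$. We define the *special* subvarieties, up to the order of the factors, by three rules.

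- In a single factor they are the periodic points, the symmetry lines and the whole plane.
- A product of special subvarieties is special.
- A special subvariety remains special when we adjoin a coordinate $x_j=\tau(x_i)$, where $\tau$ is a polynomial automorphism with $\tau f_i^a\tau^{-1}=f_j^b$ for some nonzero integers $a,b$.

For maps defined over $\overline{\mathbf Q}$, let $h$ be the sum of the canonical heights of the factors (see §3). It vanishes exactly at the periodic points. The next result establishes the Manin–Mumford and Bogomolov statements for $F$ in every dimension.

**Theorem 2.** *Let $F$ and the irreducible subvariety $V\subset(\mathbf C^2)^r$ be defined over $\overline{\mathbf Q}$. The following are equivalent:*

*(i) $V$ is special;*

*(ii) the periodic points of $F$ are Zariski dense in $V$;*

*(iii) for every $\epsilon>0$, the points with $h<\epsilon$ are Zariski dense in $V$.*

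For products of rational maps of $\mathbf P^1$, the corresponding theorem is due to Ghioca, Nguyen and Ye [GNY]. The case where $V$ is the diagonal of $\mathbf C^2\times\mathbf C^2$ contains the theorem of [DF] on two maps with a Zariski dense set of common periodic points. For curves we can remove the assumption on the field; we do not do this for $\dim V>1$.

**Theorem 3.** *For any complex Hénon maps $f_1,\dots,f_r$, an irreducible curve in $(\mathbf C^2)^r$ contains infinitely many periodic points of $F$ if and only if it is special.*

Let us describe the argument for Theorem 1. As in [DF], arithmetic equidistribution shows that the forward and backward Green functions induce the same measure $\nu$ on $C$, up to a factor. The difficulty is to produce an algebraic symmetry from this. We consider the curves $(f^n,f^{-n})(C)$ in $\mathbf C^4$. If their union is Zariski dense, a second use of equidistribution shows that $f^nz$ and $f^{-n}z$ become independent along a subsequence, when $z$ is distributed by $\nu$. The Correlation Lemma of §2, whose proof uses the product structure and the Shadowing Lemma of [BLS1], [BLS2], shows that this cannot happen. So the curves lie in a proper invariant subvariety, and this gives the graph of the symmetry.

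Using equidistribution twice goes back to Ullmo [U] and Zhang [Z2]. The study of local symmetries of Julia sets goes back to Levin [Lv]. Rescaling at a saddle point and the specialization of periodic points are ideas taken from [DF].

## §2. Pesin boxes, unstable slices and the Correlation Lemma.

**Green functions.** By [FM] we may choose coordinates in which $f$ is a composition of maps $(x,y)\mapsto(p(x)-ay,x)$, with $p$ monic of degree at least 2. We call this the normal form. After a linear change of coordinates, $f^{-1}$ is also in normal form. Set
$$G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|,\qquad K^\pm=\{G^\pm=0\},\qquad T^\pm=dd^cG^\pm .$$
The functions $G^\pm$ are continuous and plurisubharmonic (psh), are pluriharmonic off $K^\pm$, and satisfy $G^\pm\circ f^{\pm1}=dG^\pm$. We have $\mu=T^+\wedge T^-$ and
$$G:=\max(G^+,G^-)=\log^+\|\cdot\|+O(1),\qquad (dd^cG)^2=\mu. \tag{1}$$
The $G^\pm$ depend continuously on the coefficients of $f$, and the $O(1)$ is locally uniform in them; see [BS1]. By [FS], $T^\pm$ is the only positive closed $(1,1)$-current of mass 1 on $\mathbf P^2$ supported in $\overline{K^\pm}$.

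The functional equation gives
$$d^nG\le G\circ f^n+G\circ f^{-n},\qquad G\circ f^n\le d^nG^++d^{-n}G^-. \tag{2}$$
Comparing growth at infinity along an algebraic curve $C$, we obtain
$$\deg f^nC+\deg f^{-n}C\ge d^n\deg C. \tag{3}$$
In particular no curve is periodic.

Let $\alpha$ be a nonconstant regular map from an irreducible affine curve to $\mathbf C^2$, and suppose $dd^c(G\circ\alpha)$ has mass at most $D$. Then the masses $M^\pm$ of $dd^c(G^\pm\circ\alpha)$ satisfy
$$\frac1{4dD}\le M^\pm\le D. \tag{4}$$
Indeed, (2) gives $1\le d^nM^\pm+d^{-n}D$, and we take the least $n$ with $d^n\ge2D$.

**Pesin boxes.** We use the following facts from [BS3], [BLS1] and [BLS2, §2].

(P1) The measure $\mu$ is mixing and hyperbolic. For almost every $x$, the manifold $W^u(x)$ is the image of an injective holomorphic immersion $\psi_x:\mathbf C\to K^-$, measurable in $x$, with $\psi_x(0)=x$ and $\|\psi_x'(0)\|=1$. We have $f^n\psi_x(z)=\psi_{f^nx}(\Lambda_n(x)z)$, where $\Lambda_n(x)\to\infty$. The measure $\rho_x=dd^c(G^+\circ\psi_x)$ has no atoms and has $0$ in its support. It satisfies $\Lambda_n(x)^*\rho_{f^nx}=d^n\rho_x$.

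(P2) There are an open affine bidisk $B$, with coordinates $(\xi,\eta)$, and a compact Pesin box $P\subset B$ with $\mu(P)>0$. The local stable manifolds of the points of $P$ form a continuous family of disjoint vertical graphs
$$W_s=\{u_s=0\},\qquad u_s=\xi-w_s(\eta).$$
The measure $\mu|_P$ is the product of a non-atomic measure $\ell$ on the set of indices $s$ and a non-atomic measure on the set of local unstable manifolds. On $B$, the current $T'=\int[W_s]\,d\ell(s)$ satisfies $T'\le T^+$ and $T'\wedge T^-\ne0$.

(P3) For $\ell$-almost every $s$, $W_s$ is a limit of vertical graphs contained in stable manifolds of saddle points. This is the Shadowing Lemma, applied to a recurrent point of $P\cap W_s$.

(P4) Let a disk $\Delta$ meet $W_s$ transversally at $z$. For every large $n$ such that $W_s$ meets $P\cap f^{-n}P$, the map $f^n$ sends a neighborhood of $z$ in $\Delta$ onto a horizontal graph in $B$. The distance from $f^nz$ to $P$ tends to 0 along these $n$.

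The potential $v=\int\log|u_s|\,d\ell(s)$ of $T'$ is continuous, because $v$ and $G^+-v$ are both psh and their sum is continuous.

**Lemma 1.** *For almost every $x$, every holomorphic germ $\gamma:(\mathbf C,0)\to(K^-,x)$ has the form $\psi_x\circ k$, with $k$ a holomorphic germ fixing $0$.*

*Proof.* By (1), the maps $f^{-j}\gamma$, $j\ge0$, are uniformly bounded near 0. Hence $\mathrm{dist}(f^{-j}\gamma(z),f^{-j}x)\le C|z|$.

Pesin theory gives $\theta>0$ such that, for every $\epsilon>0$, there is $c=c(x,\epsilon)>0$ with the following property. A point whose $j$-th preimage is within $ce^{-\epsilon j}$ of $f^{-j}x$ for all $0\le j\le n$ lies within $c^{-1}e^{-\theta n}$ of $W^u_{loc}(x)$.

So if $u$ is a local equation of $W^u_{loc}(x)$, then $u\circ\gamma=O(e^{-\theta n})$ on a disk of radius $c'e^{-\epsilon n}$. Thus $u\circ\gamma$ vanishes to order at least $\theta/\epsilon$ for every $\epsilon$, and it is zero. $\square$

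**Unstable slices.** Cantat and Dujardin [CD] proved that a slice of the Julia set is never a smooth curve. We need only a special case, for which we give a short proof.

**Lemma 2.** *If $\psi:\mathbf C\to K^-$ is holomorphic and injective, then the support of $dd^c(G^+\circ\psi)$ is not a real line.*

*Proof.* Suppose the support is $\mathbf R$. Then $G^+\circ\psi$ is nonnegative, vanishes on $\mathbf R$, and is harmonic in both half-planes. So it is a multiple of $|\mathrm{Im}\,z|$ in each. After replacing $z$ by a real multiple, it equals $\mathrm{Im}\,z$ in the upper half-plane and is at most $|\mathrm{Im}\,z|$ in the lower one.

On $\Omega=\{|x|>\max(|y|,R)\}$, with $R$ large, there is a holomorphic function $\varphi$ with $\log|\varphi|=G^+$ and $\varphi\circ f=\varphi^d$, such that $\varphi/x\to1$ uniformly as $x\to\infty$ [HO]. For large $\zeta$, the set $L_\zeta=\{\varphi=\zeta,\ |y|<|\zeta|/4\}$ is a graph over a disk in the $y$-axis, and $\partial\varphi/\partial x=1+o(1)$ on it. The normal form shows that $|y|\le C(1+|x|)^{1/2}$ on $K^-$ and on $f(\Omega)$.

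The form $\omega=\varphi\,dy/(\partial\varphi/\partial x)$ satisfies $d\log\varphi\wedge\omega=dx\wedge dy$. Hence $f^*\omega=(\mathrm{Jac}\,f/d)\,\omega$ along the level sets of $\varphi$.

Put
$$t=2\pi d^2,\qquad D(z)=y(\psi(z+t))-y(\psi(z)).$$
For large $\mathrm{Im}\,z$, the function $\varphi(f^{-2}\psi(z))$ is a unimodular constant times $e^{-iz/d^2}$. So $f^{-2}\psi(z)$ and $f^{-2}\psi(z+t)$ lie on the same $L_\zeta$, where $|\zeta|=e^{\mathrm{Im}\,z/d^2}$. The integral of $\omega$ between them is $O(|\zeta|^{3/2})$. Applying $f^2$, we find that the integral of $\omega$ from $\psi(z)$ to $\psi(z+t)$ in $L_{\zeta^{d^2}}$ is also $O(|\zeta|^{3/2})$. This integral equals $\zeta^{d^2}D(z)(1+o(1))$. Since $d^2\ge4$,
$$|D(z)|\le Ce^{-\frac58\mathrm{Im}\,z}\qquad\text{for large }\mathrm{Im}\,z.$$

On the other hand $|D(z)|\le Ce^{|\mathrm{Im}\,z|/2}$ everywhere, by (1) and the bound on $y$. Thus $D(z)e^{-iz/2}$ is bounded and tends to 0 as $\mathrm{Im}\,z\to+\infty$. By Liouville's theorem $D=0$. For large $\mathrm{Im}\,z$, the points $\psi(z)$ and $\psi(z+t)$ then have the same $\varphi$ and the same $y$. So they coincide, contrary to injectivity. $\square$

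Now let $g$ be a second Hénon map. We use subscripts to distinguish the objects attached to $f$ and $g$. Say that $(x,y)$ is a *matched pair* if, for some holomorphic germ $k$ fixing $0$ and some $c>0$,
$$k^*\rho_{g,y}=c\,\rho_{f,x}\quad\text{near }0.$$

**Lemma 3.** *A measurable set of matched pairs has $\mu_f\otimes\mu_g$-measure zero.*

*Proof.* Otherwise some $y$ is matched with a set of points $x$ of positive measure. The germs $k$ are nonconstant, since $0\in\mathrm{supp}\,\rho_x$. So each is a power of a univalent germ. The same exponent occurs on a set of positive outer measure. Any two points $x,x'$ of this set satisfy
$$\rho_x=c\,k^*\rho_{x'}\quad\text{near }0,\qquad k\text{ univalent},\quad k(0)=0. \tag{5}$$
From now on only $f$ is involved.

By Lusin's theorem, choose a compact set $P_0\subset P$ of positive measure on which (P1) holds and $\psi_p$ is continuous in $p$. We may assume $P_0=\mathrm{supp}(\mu|_{P_0})$. Since $\mu\otimes\mu$ is ergodic, we may choose $x,x'$ in (5) so that the returns of $(f^nx,f^nx')$ to $P_0\times P_0$ accumulate at every point of $P_0\times P_0$.

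Fix $p,p'\in P_0$ and a sequence of returns converging to $(p,p')$. Put $k_n(z)=\Lambda_n(x')k(z/\Lambda_n(x))$. Then
$$\rho_{f^nx}=c\,k_n^*\rho_{f^nx'}$$
on disks which exhaust $\mathbf C$, and $k_n(z)=A_nz(1+o(1))$ locally uniformly, where $A_n=k_n'(0)$.

If a subsequence of $A_n$ tended to 0, the unit disk would have $\rho_p$-measure at most $c\,\rho_{p'}(\{0\})=0$, which is false. The same argument for $k^{-1}$ shows that $A_n$ is bounded. Passing to a limit, we obtain
$$\rho_p=c\,A^*\rho_{p'}\quad\text{on }\mathbf C, \tag{6}$$
for some linear map $A\ne0$. The constant $c$ does not depend on $p,p'$.

By recurrence and (P2), we may choose $p\in P_0$ which returns to $P_0$ infinitely often, and such that $W^u(p)$ contains a second point of $P_0$. Write $\rho=\rho_p$, and consider the group of affine maps of $\mathbf C$ which multiply $\rho$ by a constant.

Apply (6) with $p'=f^np$, where $cd^n\ne1$. This gives a linear element of the group which multiplies $\rho$ by a constant other than 1. Its coefficient cannot have modulus 1, so the group contains a map $z\mapsto\kappa z$ with $|\kappa|<1$. Next apply (6) with $p'\in W^u(p)$, $p'\neq p$. Since $\psi_{p'}$ is an affine reparametrization of $\psi_p$, this gives an element which moves 0.

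The commutator of these two elements is a nontrivial translation which preserves $\rho$. Conjugating by powers of $\kappa$ gives arbitrarily small ones. The translations preserving $\rho$ form a closed group, which therefore contains a real line. After a rotation, $\rho$ is invariant under $\mathbf R$, and its support is $\mathbf R+i\Sigma$ with $0\in\Sigma$.

Let $u=G^+\circ\psi_p$. For real $t$, the function $u(z+t)-u(z)$ is harmonic and vanishes on $\mathbf R+i\Sigma$. If $\Sigma$ had an accumulation point, this function would vanish identically. Then $u$ would be a nonnegative convex function of $\mathrm{Im}\,z$ vanishing on $\Sigma$, and $\Sigma$ would have at most two points, which is absurd. So $\Sigma$ is discrete. Invariance under $z\mapsto\kappa z$ now shows that $\mathrm{supp}\,\rho=\mathbf R$. This contradicts Lemma 2. $\square$

**Slicing by stable manifolds.** All wedge products below are products of a positive closed current with currents having continuous local potentials. They are continuous under weak convergence of the former and locally uniform convergence of the (psh) potentials. The next lemma adapts the convergence argument of [BS3, §1].

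**Lemma 4.** *Let $U$ be a complex manifold of dimension $k$, and let $q:U\to\mathbf C^2$ be holomorphic. Let $\Theta$ be a product of $k-1$ positive closed $(1,1)$-currents with continuous potentials. If $\Theta\wedge q^*T^+\ne0$, then $\Theta\wedge(f^nq)^*T'\ne0$ on $(f^nq)^{-1}B$ for all large $n$.*

*Proof.* Choose a real test function $\chi_0$ with $c=\int\chi_0^2\,\Theta\wedge q^*T^+>0$, and set
$$R_n=d^{-n}(f^nq)_*(\chi_0^2\Theta).$$
Since $d^{-n}\log(1+\|f^n\|^2)^{1/2}\to G^+$ locally uniformly, the mass of $R_n$ in $\mathbf P^2$ tends to $c$. The mass of $dd^cR_n$ is $O(d^{-n})$. By the Cauchy–Schwarz inequality, the mass of $dR_n$ is $O(d^{-n/2})$. Thus every limit of $R_n$ is closed and supported in $\overline{K^-}$, and so $R_n\to cT^-$.

Let $\chi\ge0$ be a test function in $B$ with $\int\chi\,T'\wedge T^->0$. Integration by parts gives
$$d^{-n}\int\chi_0^2\,\Theta\wedge(f^nq)^*(\chi T')=\langle R_n,v\,dd^c\chi\rangle+O(d^{-n/2})\longrightarrow c\int\chi\,T'\wedge T^->0.\quad\square$$

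**Lemma 5.** *Let $q:U\to B$ be holomorphic, and let $Z$ be an effective analytic cycle of dimension $j$ in $U$. Let $\Theta$ be a real linear combination of products of $j-1$ positive closed $(1,1)$-currents with continuous potentials. If $[Z]\wedge q^*T^+\wedge\Theta=0$, then for $\ell$-almost every $s$ the divisor $Z_s$ of $u_s\circ q$ on $Z$ is defined, and $[Z_s]\wedge\Theta=0$.*

*Proof.* The graphs $W_s$ are disjoint. So $u_s\circ q$ vanishes identically on a component of $Z$ for only countably many $s$. By (P3) and continuity, it suffices to prove the conclusion with $W_s$ replaced by a graph $\{u=0\}$, $u=\xi-w(\eta)$, in the stable manifold of a saddle point. Let $Z'$ be the divisor of $u\circ q$ on $Z$.

Let $N$ be the period of the saddle, $\Lambda$ its unstable multiplier, and $\psi$ a parametrization of its unstable manifold centered at the saddle. Then
$$f^{Nn}\bigl(w(\eta)+\Lambda^{-n}\zeta,\ \eta\bigr)\longrightarrow\psi(A(\eta)\zeta)$$
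locally uniformly, where $A$ is holomorphic and has no zeros. This is the usual inclination lemma. In coordinates whose axes are the invariant manifolds, $f^N$ multiplies the unstable coordinate by $\Lambda(1+O(\|\cdot\|))$, and the errors are summable along the orbits in question.

Write $\eta$ also for $\eta\circ q$. On $U\times\mathbf C$, the psh functions
$$\Gamma_n=d^{Nn}G^+\bigl(w(\eta)+\Lambda^{-n}\zeta,\ \eta\bigr)$$
converge locally uniformly to $\Gamma=G^+(\psi(A(\eta)\zeta))$. Let $Z_n$ be the divisor of $u\circ q-\Lambda^{-n}\zeta$ on $Z\times\mathbf C$. It is a graph over $Z$, on which $\Gamma_n=d^{Nn}G^+\circ q$. Hence $[Z_n]\wedge dd^c\Gamma_n\wedge\Theta=0$.

Since $[Z_n]\to[Z'\times\mathbf C]$, we obtain $[Z'\times\mathbf C]\wedge dd^c\Gamma\wedge\Theta=0$. In the coordinate $\zeta'=A(\eta)\zeta$, this measure is the product of $[Z']\wedge\Theta$ and $dd^c(G^+\circ\psi)$. The second factor is nonzero: otherwise $G^+\circ\psi=0$, and $\psi$ would be bounded by (1). So $[Z']\wedge\Theta=0$. $\square$

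**The Correlation Lemma.** *Let $V$ be a complex manifold of dimension $k$. Let $S=\bigwedge_{l=1}^{k-1}p_l^*T^+_{f_l}$, where the $f_l$ are Hénon maps and the $p_l:V\to\mathbf C^2$ are holomorphic. Let $f,g$ be Hénon maps, and let $\alpha,\beta:V\to\mathbf C^2$ be holomorphic. Suppose that*
$$S\wedge\alpha^*T_f^+\qquad\text{and}\qquad S\wedge\beta^*T_g^+$$
*are positive multiples of the same probability measure $\nu$. If $n_j,m_j\to\infty$ and $n_j\log d_f-m_j\log d_g$ is bounded, then $(f^{n_j}\alpha,g^{m_j}\beta)_*\nu$ does not converge to $\mu_f\otimes\mu_g$.*

*Proof.* The hypothesis is unchanged if we replace $p_l$ by $f_l^np_l$, or $\alpha$ by $f^n\alpha$. So, applying Lemma 4 to each factor in turn, we may assume that there is a relatively compact open set $U\subset V$ which the $p_l$ and $\alpha$ map into the corresponding bidisks, and on which
$$\nu'=\bigwedge_l p_l^*T'_{f_l}\wedge\alpha^*T'_f\ne0.$$
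We have $\nu'\le C\nu$.

Choose $c>0$ so that $H=G^+_g\circ\beta-c\,G^+_f\circ\alpha$ satisfies $S\wedge dd^cH=0$. Slicing successively, we write
$$\bigwedge_l p_l^*T'_{f_l}=\int[\Delta_t]\,dt.$$
Here $t=(s_1,\dots,s_{k-1})$, $dt$ is the product of the measures $\ell$, and $\Delta_t$ is the one-dimensional cycle cut out by the equations $u_{s_l}\circ p_l=0$. (If $k=1$, there is a single cycle $\Delta=U$.) Applying Lemma 5 successively, we see that $H$ is harmonic on the regular part of $\Delta_t$ for almost every $t$. Moreover
$$\nu'=\iint[\Delta_t\cap\alpha^{-1}W_s]\,d\ell(s)\,dt. \tag{7}$$

The tangencies of the lamination $\{W_s\}$ with a disk not contained in a leaf are isolated [BLS1, Lemma 6.4]. So for fixed $t$, the intersection in (7) is transversal, and takes place at regular points, for all but countably many $s$. Thus through $\nu'$-almost every $z$ there passes a disk on which $H$ is harmonic, and which $\alpha$ immerses transversally to the leaf $W_{s(z)}$ containing $\alpha(z)$. By (7), the distribution of $s(z)$ is absolutely continuous with respect to $\ell$.

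Let $A_n$ be the set of $s$ such that $W_s$ meets $P\cap f^{-n}P$. By mixing and the product structure,
$$\liminf\ell(E\cap A_n)\ge\mu_f(P)\,\ell(E)$$
for every Borel set $E$. Therefore $\liminf\nu'\{z:s(z)\in A_n\}>0$.

Now apply (P4). We obtain $\delta>0$ and, for each large $j$, a set $X_j\subset\mathrm{supp}\,\nu'$ with $\nu(X_j)\ge\delta$ and the following property. For each $z\in X_j$ there is a holomorphic map $\phi$ from the unit disk to $U$ such that

- $\phi(0)=z$ and $H\circ\phi$ is harmonic;
- $\gamma_1=f^{n_j}\alpha\phi$ takes its values in $B$, and $\|\gamma_1'(0)\|\ge\delta$.

Put $\gamma_2=g^{m_j}\beta\phi$ and $c_j=c\,d_g^{m_j}/d_f^{n_j}$. The numbers $c_j$ lie in a compact subset of $(0,\infty)$. The function
$$G_g^+\circ\gamma_2-c_j\,G_f^+\circ\gamma_1=d_g^{m_j}H\circ\phi$$
is harmonic and uniformly bounded below. It vanishes at 0, because both Green functions vanish on $\mathrm{supp}\,\nu$. By Harnack's inequality, $G_g^+\circ\gamma_2$ is locally uniformly bounded. Since $U$ is relatively compact, $G_f^-\circ\gamma_1$ and $G_g^-\circ\gamma_2$ tend to 0 uniformly as $j\to\infty$. By (1), the pairs $(\gamma_1,\gamma_2)$ form a normal family.

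Let $\Sigma$ be the compact set of all limits of points $(f^{n_j}\alpha(z_j),g^{m_j}\beta(z_j))$, with $z_j\in X_j$, along subsequences. Each $(x,y)\in\Sigma$ is the center of a limit pair of disks $\gamma_1$ in $K_f^-$ and $\gamma_2$ in $K_g^-$. These satisfy $\gamma_1'(0)\ne0$, and $dd^c(G_g^+\circ\gamma_2)$ is a positive multiple of $dd^c(G_f^+\circ\gamma_1)$. By Lemma 1, $\mu_f\otimes\mu_g$-almost every point of $\Sigma$ is a matched pair. So $(\mu_f\otimes\mu_g)(\Sigma)=0$ by Lemma 3. But every weak limit of $(f^{n_j}\alpha,g^{m_j}\beta)_*\nu$ gives $\Sigma$ mass at least $\delta$. $\square$

## §3. Proofs of the theorems.

Let $f$ be in normal form and defined over a number field $\mathbf K\subset\mathbf C$. The function $G$ and its analogues at the other places define a semipositive adelic metric on $\mathcal O_{\mathbf P^2}(1)$; see [Ka], [Le]. The associated *canonical height* $h_f$ is nonnegative. On $\overline{\mathbf Q}^2$ it vanishes exactly at the periodic points, and it satisfies $h_f\circ f^{\pm1}\le d\,h_f$.

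A sequence of algebraic points is *small* if its heights tend to 0. It is *generic* if every proper subvariety contains only finitely many of its terms. We use Yuan's theorem [Y], combined with Zhang's inequalities [Z1], in the following form.

*Let $X$ be a geometrically irreducible projective variety of dimension $k$ over $\mathbf K$. Let $L$ be an ample line bundle with a semipositive adelic metric whose height is nonnegative. Then the Galois orbits of any generic small sequence equidistribute in $X(\mathbf C)$ with respect to $c_1(L)^k/(L^k)$.*

By (1), the limit for $\mathbf P^2\times\mathbf P^2$ with the height $h_f+h_g$ is $\mu_f\otimes\mu_g$.

Suppose that $V$ satisfies (iii) of Theorem 2 and has dimension $k\ge1$. Take $\mathbf K$ large enough to define $V$ and the normal forms, and fix a generic small sequence in $V$. Let $\pi_i$ be the projection of $V$ to the $i$-th plane, and let $E=\{1,\dots,r\}\times\{+,-\}$. For $e=(i,\pm)$ put
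$$f_e=f_i^{\pm1},\qquad\pi_e=\pi_i,\qquad T_e=\pi_i^*T^\pm_{f_i}.$$
If $I$ is a list of elements of $E$, unordered and possibly with repetitions, let $T_I$ be the product of the corresponding currents on $V_{reg}$.

**Lemma 6.** *The Galois orbits of the sequence converge to a probability measure $\nu$ on $V_{reg}$. For each list $I$ of length $k$ we have $T_I=c_I\nu$, with $c_I\ge0$. The set $\mathcal B$ of lists with $c_I>0$ has the following properties.*

*(a) Any two lists in $\mathcal B$ are joined by a chain in $\mathcal B$, each step of which replaces a single entry.*

*(b) For each $i$, some list in $\mathcal B$ has at least $\dim\pi_i(V)$ entries in $\{(i,+),(i,-)\}$.*

*Proof.* Fix $N$, and embed $V$ in a product of copies of $\mathbf P^2$ by the maps $f_i^n\pi_i$, $|n|\le N$. On the closure, let $D_{i,n}$ be the pullback of the line at infinity, with its canonical metric. Our sequence is small for every combination $\sum a_{i,n}D_{i,n}$ with positive integer coefficients, and each such combination is ample.

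The resulting limit measure has continuous potentials, so it gives no mass to proper subvarieties. As it is the limit of one fixed sequence of orbits, it does not depend on $N$ or on the coefficients. Call it $\nu$. Comparing coefficients of polynomials in the $a_{i,n}$, we see that any product of $k$ of the currents $dd^c(G_{f_i}\circ f_i^n\pi_i)$ equals $\nu$ times the corresponding intersection number.

Since $d^{-n}G\circ f^{\pm n}\to G^\pm$ locally uniformly, it follows that $T_I=c_I\nu$. Moreover, the polynomial $Q(t)=\int(\sum t_eT_e)^k$ is the limit of the polynomials
$$\Bigl(\sum_{i,\pm}t_{i,\pm}\,d_i^{-n}D_{i,\pm n}\Bigr)^k.$$
By Brändén and Huh [BH], the volume polynomial of a family of nef divisors is Lorentzian, a limit of Lorentzian polynomials is Lorentzian, and the support of a Lorentzian polynomial is M-convex. M-convexity says that if $I,J\in\mathcal B$ and $e$ occurs more often in $I$ than in $J$, then there is $e'$, occurring more often in $J$ than in $I$, such that $I-e+e'\in\mathcal B$. This gives (a).

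By (2), the divisor $d_i^{-n}(D_{i,n}+D_{i,-n})-D_{i,0}$ is effective on a smooth model, and all the $D_{i,n}$ are nef. So if we set $t_{i,+}=t_{i,-}=t_i$, each coefficient of $Q$ is at least the corresponding coefficient of $(\sum t_iD_{i,0})^k$. With $b=\dim\pi_i(V)$, we have $D_{i,0}^{\,b}\cdot(\sum_jD_{j,0})^{k-b}>0$. This gives (b). $\square$

**Lemma 7.** *Let $f,g$ be Hénon maps.*

*(a) Let $Y\ne\mathbf C^2\times\mathbf C^2$ be an irreducible subvariety invariant under $f\times g$, on which neither projection is constant. Then $Y$ is the graph of a polynomial automorphism $\tau$ with $\tau f\tau^{-1}=g$.*

*(b) Suppose that a polynomial automorphism $\tau$ fixes an irreducible curve $C$ pointwise, and that $\tau f^a\tau^{-1}=f^{-b}$ with $a,b>0$. Then $C$ is a symmetry line of $f$.*

*Proof.* (a) As there are no periodic curves, both projections of $Y$ are dominant. If $\dim Y=3$, the general fibers of the second projection are plane curves of bounded degree, which $f$ and $f^{-1}$ permute. This contradicts (3). So $\dim Y=2$.

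Consider the normalization of the first plane in the function field of $Y$. It is a finite cover of $\mathbf C^2$, to which $f$ lifts. Its branch locus is invariant, and by purity it is empty or a curve. Hence it is empty, and the cover has degree 1. The same holds for the second plane. So $Y$ is the graph of a birational map $\tau$ with $\tau f=g\tau$. The polar curves of $\tau$ and $\tau^{-1}$ are invariant, hence empty.

(b) Comparing dynamical degrees gives $a=b$. Then $\tau^2$ commutes with $f^a$, so its fixed point set is $f^a$-invariant. That set contains a curve, so it is the whole plane. Thus $\tau$ is a nontrivial involution. An automorphism of $\mathbf C^2$ of finite order is conjugate to a linear one [FM]. So the fixed point set of $\tau$ is isomorphic to $\mathbf C$, and it equals $C$. $\square$

**Lemma 8.** *In the setting of Lemma 6, suppose that $I+e$ and $I+e'$ belong to $\mathcal B$. Then there are a polynomial automorphism $\tau$ and integers $a,b>0$ such that $\tau\pi_e=\pi_{e'}$ on $V$ and $\tau f_e^a\tau^{-1}=f_{e'}^b$.*

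*Proof.* Write $f,g,\alpha,\beta$ for $f_e,f_{e'},\pi_e,\pi_{e'}$. The maps $\alpha,\beta$ are nonconstant. Let $Z_{n,m}\subset\mathbf C^4$ be the Zariski closure of $(f^n\alpha,g^m\beta)(V)$. For $R\ge\log d_g$, consider the infinite set
$$N_R=\{(n,m)\in\mathbf N^2:\ |n\log d_f-m\log d_g|\le R\}.$$
Let $Y_R$ be the Zariski closure of the union of the $Z_{n,m}$ with $(n,m)\in N_R$.

We claim that $Y_R\ne\mathbf C^4$. Suppose otherwise, and enumerate the hypersurfaces $H_1,H_2,\dots$ defined over $\overline{\mathbf Q}$. Choose $(n_j,m_j)\in N_R$ tending to infinity with $Z_{n_j,m_j}\not\subset H_1\cup\dots\cup H_j$. Then choose $z_j$ so far along our sequence in $V$ that the point $z_j'=(f^{n_j}\alpha,g^{m_j}\beta)(z_j)$ has these properties:

- it lies outside $H_1\cup\dots\cup H_j$;
- its height is less than $1/j$;
- the uniform measure on its Galois orbit is within $1/j$ of $(f^{n_j}\alpha,g^{m_j}\beta)_*\nu$, for a fixed metric on the probability measures on $\mathbf P^2\times\mathbf P^2$.

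The sequence $(z_j')$ is generic and small in $\mathbf P^2\times\mathbf P^2$. By Yuan's theorem,
$$(f^{n_j}\alpha,g^{m_j}\beta)_*\nu\longrightarrow\mu_f\otimes\mu_g.$$
This contradicts the Correlation Lemma, applied on $V_{reg}$ with $S=T_I$. The claim follows.

Choose $R$ for which $\dim Y_R$ is maximal, and let $Y$ be a component of that dimension. For each $(a,b)\in N_R$, the variety $(f^a\times g^b)(Y)$ lies in $Y_{2R}$, so it is one of the finitely many components of $Y_{2R}$. Hence $Y$ is invariant under $f^a\times g^b$ for some $a,b>0$.

The component $Y$ contains some $Z_{n,m}$. Then $(f^{-n}\times g^{-m})(Y)$ is a proper subvariety, invariant under $f^a\times g^b$, which contains $(\alpha,\beta)(V)$. We conclude by Lemma 7(a). $\square$

*Proof of Theorem 2.* Periodic points are Zariski dense in the plane by [BLS2], and in symmetry lines by [DF, §7]. Conjugacies between iterates preserve them. So (i) implies (ii). It is clear that (ii) implies (iii).

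Assume (iii). We first treat $r=1$. A point satisfying (iii) has height zero and is periodic, and the plane is special. If $V$ is a curve, then by (4) both $(1,+)$ and $(1,-)$ belong to $\mathcal B$. Lemma 8, with $I$ empty, and Lemma 7(b) show that $V$ is a symmetry line.

For $r>1$ we use induction. The closure of any coordinate projection of $V$ again satisfies (iii). If some $\pi_i$ is constant, we remove that factor and apply the inductive hypothesis.

Suppose next that $\mathcal B$ contains lists $I+e$ and $I+e'$, where $e$ and $e'$ belong to different factors $i$ and $j$. By Lemma 8, $x_j=\tau(x_i)$ on $V$, where $\tau$ conjugates a nontrivial power of $f_i$ to a power of $f_j$. We remove the $j$-th factor and again conclude by induction.

In the remaining case, Lemma 6(a) shows that the number $b_i$ of entries belonging to the $i$-th factor is the same for all lists in $\mathcal B$. By Lemma 6(b),
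$$\dim V=\sum b_i\ge\sum\dim\pi_i(V).$$
So $V$ is the product of the closures of the $\pi_i(V)$. Each of these is special by the case $r=1$. $\square$

We now pass to maps with arbitrary complex coefficients.

**Lemma 9.** *Let $f,g$ be complex Hénon maps. Let $C\subset\mathbf C^2\times\mathbf C^2$ be an irreducible curve whose projections $\alpha,\beta$ are nonconstant, and which contains infinitely many periodic points of $f\times g$. Then there are a polynomial automorphism $\tau$ and integers $a,b>0$ with $\tau\alpha=\beta$ on $C$ and $\tau f^a\tau^{-1}=g^b$.*

*Proof.* Put $f$ and $g$ in normal form. The data are defined over a finitely generated $\overline{\mathbf Q}$-algebra. So they form the fiber at a point $s_0\in M(\mathbf C)$ of a family $(f_s,g_s,C_s)$ over a smooth affine $\overline{\mathbf Q}$-variety $M$, where $s_0$ lies over the generic point. After shrinking $M$, the maps $f_s,g_s$ are in normal form of constant degrees. The $C_s$ form a flat family of irreducible curves of bounded degree, with nonconstant projections.

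For each $n$, the fixed point scheme of $(f_s\times g_s)^n$ is finite and flat over $M$. Indeed, it is given by a cyclic system of equations $p_j(x_j)=x_{j+1}+a_jx_{j-1}$ with monic $p_j$. Fix $s\in M(\overline{\mathbf Q})$. Every periodic point on $C$ then specializes to a periodic point on $C_s$.

If $N$ distinct periodic points specialize to the same point $z$, then $z$ has multiplicity at least $N$ as a fixed point of some iterate. By Shub and Sullivan [SS], a fixed point which is isolated for all iterates has bounded multiplicity under iteration. So $C_s$ contains infinitely many periodic points. By (4) and Lemma 8, there is an automorphism $\tau_s$ with $\tau_s\alpha=\beta$ on $C_s$ which conjugates a positive power of $f_s$ to a positive power of $g_s$.

Such a conjugacy maps $K^\pm_{f_s}$ onto $K^\pm_{g_s}$. By the uniqueness theorem of [FS],
$$G^\pm_{g_s}\circ\tau_s=c_s^\pm\,G^\pm_{f_s}$$
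for some constants $c_s^\pm>0$. Restricting to $C_s$ and using (4), we see that the $c_s^\pm$ lie in a compact subset of $(0,\infty)$ independent of $s$. By (1), the maps $\tau_s$ and $\tau_s^{-1}$ have bounded degrees and bounded coefficients for $s$ near $s_0$.

The set $M(\overline{\mathbf Q})$ is dense in $M(\mathbf C)$, so we may let $s\to s_0$ and extract a limit $\tau$. It is a polynomial automorphism with $\tau\alpha=\beta$ on $C$, and $G_g^\pm\circ\tau$ is proportional to $G_f^\pm$. By Lamy's theorem [La], two Hénon maps whose forward Green functions are proportional have a common positive iterate. We apply this to $\tau f\tau^{-1}$ and $g$. $\square$

*Proof of Theorem 1.* Suppose that $C$ contains infinitely many periodic points. Apply Lemma 9 to $f$, to $g=f^{-1}$, and to the diagonal copy of $C$. We obtain $\tau$ which fixes $C$ pointwise and satisfies $\tau f^a\tau^{-1}=f^{-b}$. By Lemma 7(b), $C$ is a symmetry line. The converse is in [DF, §7]. $\square$

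*Proof of Corollary 1.* We saw in Lemma 7 that a symmetry line is isomorphic to $\mathbf C$. The relation $\sigma f^a\sigma=f^{-a}$ gives $(\mathrm{Jac}\,f)^{2a}=1$. $\square$

*Proof of Theorem 3.* Suppose that the curve contains infinitely many periodic points. Its constant coordinates are then periodic points. Choose a nonconstant coordinate $x_i$. The closure of its image is a symmetry line, by Theorem 1. By Lemma 9, every other nonconstant coordinate has the form $x_j=\tau_j(x_i)$, where $\tau_j$ conjugates a power of $f_i$ to a power of $f_j$. So the curve is special. The converse follows as in Theorem 2. $\square$
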